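# Dar's conjecture up to a universal constant, and Brunn–Minkowski stability with optimal dependence on the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Dar's strengthening of the Brunn–Minkowski inequality up to a universal constant, for all convex bodies in all dimensions. This gives the optimal order $n^{-2}$ of the stability constant in the Brunn–Minkowski and anisotropic isoperimetric inequalities for convex bodies, as conjectured by Harutyunyan. It also gives the optimal order $n^{-1}$ in the Prékopa–Leindler inequality for log-concave functions.

## 1. Introduction

Malliaris, Melbourne, Roberto and Roysdon [MMRR] lift strengthenings of the Brunn–Minkowski inequality from sets to functions. Their main example, the logarithmic Brunn–Minkowski conjecture, has since been proved for symmetric bodies [OAI], and for centered bodies with its equality cases [LSX]. This paper concerns another classical conjectured strengthening, which needs no symmetry. We attack it through a functional lifting.

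For convex bodies $K,L\subset\mathbb R^n$ put
$$k=|K|^{1/n},\qquad l=|L|^{1/n},\qquad m=\max_x|K\cap(L+x)|^{1/n}.$$
Dar [D] conjectured in 1999 that
$$|K+L|^{1/n}\ \ge\ \frac{kl}{m}+m\ =\ k+l+\frac{(k-m)(l-m)}{m}.\tag{1.1}$$

**Previous results.** Dar verified (1.1) for some special pairs, such as ellipsoids. Xi and Leng [XL] proved it in the plane. Milman, Nakamura and Tsuji [MNT] proved $|K+L|^{1/n}\ge kl/m$, which is weaker than Brunn–Minkowski when $K$ and $L$ are close.

For close bodies, the known results take the form
$$\Big|\frac{K+L}2\Big|^{1/n}\ge 1+\gamma_n\min_x|K\triangle(L+x)|^2\qquad(|K|=|L|=1).$$
This inequality is due to Figalli, Maggi and Pratelli [FMP1, FMP2], who obtained $\gamma_n$ of order $n^{-14}$. Segal [S] improved this to $n^{-7}$. The estimate of Kolesnikov and Milman [KM], combined with the solution of the KLS conjecture [SZ, BKL], gives $n^{-5}$. Segal observed that (1.1) would give $n^{-2}$, and Harutyunyan [H] conjectured that this is the true order.

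**New results.**

**Theorem 1.** *There is a universal constant $c\in(0,\frac12]$ such that, for every $n$ and all convex bodies $K,L\subset\mathbb R^n$ with $k\ge l$,*
$$|K+L|^{1/n}\ \ge\ k\Big(\frac lm\Big)^{c}+l\Big(\frac ml\Big)^{c}\tag{1.2}$$
*and*
$$|K+L|^{1/n}\ \ge\ k+l+\frac{c^2}{16}\cdot\frac{(k-m)(l-m)}{m}.\tag{1.3}$$
*If $K$ and $L$ have the same centroid, then (1.2) also holds with $|K\cap L|^{1/n}$ in place of $m$.*

Dar's conjecture is (1.2) with $c=1$. We do not prove that value in general. In Section 7 we prove it for unconditional bodies.

**Corollary 2.** *Let $K,L$ be convex bodies of volume one with the same centroid, and let $0<t\le\frac12$. Then*
$$|(1-t)K+tL|^{1/n}\ \ge\ 1+c^2t\Big(\frac{\log|K\cap L|}{n}\Big)^2\ \ge\ 1+\frac{c^2t}{4n^2}|K\triangle L|^2 .$$
*The anisotropic perimeter satisfies*
$$\frac1n\int_{\partial K}h_L(\nu_K)\ \ge\ 1+\frac{c^2}{4n^2}|K\triangle L|^2 .$$

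The first inequality is dimension-free. A deficit $\delta$ at $t=\frac12$ forces $|K\cap L|^{1/n}\ge1-O(\sqrt\delta)$. This has the right order even when the overlap is exponentially small, where estimates for $|K\triangle L|$ say nothing.

**Corollary 3.** *Let $f,g$ be log-concave probability densities on $\mathbb R^n$ with the same barycenter. If $h$ is measurable and $h(\frac{x+y}2)\ge\sqrt{f(x)g(y)}$ for all $x,y$, then*
$$\int h\ \ge\ 1+\frac{c^2}{2(n+1)}\Big(\log\int\min(f,g)\Big)^2\ \ge\ 1+\frac{c^2}{8(n+1)}\|f-g\|_1^2 .$$

Stability for log-concave functions was proved in [BD]. The sharp exponent $2$ was obtained for general functions in [FHT], with a constant depending on $n$. The new point is the optimal dependence on $n$.

**Optimality.** For even $n$, let $K$ be a centered box with half its sides of length $e^{s}$ and half of length $e^{-s}$. Let $L$ be the box with these lengths exchanged. Then $m=e^{-s}$, $|(K+L)/2|^{1/n}=\cosh s$ and $\frac1n\int_{\partial K}h_L(\nu_K)=\cosh 2s$. Taking $s=1/n$ shows that the powers of $n$ in both corollaries are optimal. For odd $n$, multiply both boxes by a unit interval.

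**Method.** We prove a Prékopa–Leindler inequality with an intersection term (Theorem 6) by minimizing its deficit over translations and Gaussian factors. This is in the spirit of Borell's maximum principle [Bo] and of Gaussian saturation for centered functions [MNT].

At the minimum, the intersection term contributes the matrix $P=\operatorname{Cov}(Z,\nabla\varphi(Z))$. Here $\varphi,\psi$ are convex and $Z$ has density proportional to $e^{-\varphi-\psi}$. For quadratic $\varphi,\psi$ in isotropic position one has $0\le P\le I$, but in general $P$ need not even be symmetric. Our substitute is the dimension-free bound $\|P\|^2\le C_0\operatorname{tr}P$ of Proposition 5. It combines the moment-map computation behind the logarithmic Brunn–Minkowski inequality with Eldan's stochastic localization [E].

## 2. Notation and two cited results

We write $\|\cdot\|$ for the Hilbert–Schmidt norm and $A[x]=\langle Ax,x\rangle$. A function $U\in C^\infty(\mathbb R^n)$ is *regular* if $\varepsilon I\le\nabla^2U\le\varepsilon^{-1}I$ for some $\varepsilon>0$.

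Let $\Sigma$ be the covariance of the probability measure proportional to $e^{-U}$. For constant positive definite matrices $A,B$, the Brascamp–Lieb and Cramér–Rao inequalities give
$$A\le\nabla^2U\le B\quad\Longrightarrow\quad A\le\Sigma^{-1}\le B.\tag{2.1}$$

Apart from classical facts, we use two results, both quoted from 2026 preprints.

**Fact A** ([LSX, Lemmas 3.1 and 3.2], building on [CK, Kl, OAI]). *Let $U$ be regular, and suppose that the probability measure $\mu\propto e^{-U}$ is centered. There is a smooth convex function $\Phi$ such that $x=\nabla\Phi(y)$ is a diffeomorphism of $\mathbb R^n$ pushing $e^{-\Phi(y)}dy$ forward to $\mu$. The matrix $\tau=\nabla^2\Phi$ is positive definite and bounded. View $\tau$ as a function of $x$ and put*
$$\mathcal Av=x\cdot\nabla v-\operatorname{tr}(\tau\nabla^2v).$$
*Then $\{\mathcal A(\mathcal A-1)v:v\in C_c^\infty\}$ is dense in the orthogonal complement of the affine functions in $L^2(\mu)$.*

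**Fact B.** *There is a universal $\gamma\ge1$ such that $\operatorname{Var}(B[Z])\le\gamma^2\|B\|^2$ for every isotropic log-concave random vector $Z$ and every symmetric matrix $B$.*

Fact B is the KLS theorem [SZ, BKL] applied to quadratic forms; see also [Le]. By duality,
$$\|\mathbb E[g\,Z\otimes Z]\|\le\gamma\,(\mathbb Eg^2)^{1/2}\qquad\text{whenever }\mathbb Eg=0.\tag{2.2}$$

## 3. Convex summands of a potential

**Lemma 4.** *Let $U$ be regular and let $\mu\propto e^{-U}$ be isotropic. Let $\varphi$ be smooth with $0\le\nabla^2\varphi\le\nabla^2U$. Put $w=\mathbb E[x\cdot\nabla\varphi]$, and let $\varphi_\perp$ be $\varphi$ minus its $L^2(\mu)$ projection onto the affine functions. Then*
$$\mathbb E\varphi_\perp^2\le w\qquad\text{and}\qquad|\mathbb E\nabla\varphi_\perp|^2\le w .$$

The tensor computation in the proof is a version of the one in [OAI, LSX]. We include it because we need it for a general $\varphi$.

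*Proof.* Use the coordinates of Fact A, and sum over repeated indices. Put $\partial_a=\partial/\partial x_a$ and $D_a=\partial/\partial y_a=\tau_{ab}\partial_b$. Their formal adjoints in $L^2(\mu)$ are
$$\partial_a^*=U_a-\partial_a,\qquad D_a^*=x_a-D_a=\partial_b^*\circ\tau_{ab}.$$
Hence $[\partial_a,\partial_b^*]=U_{ab}$, $[D_a,D_b^*]=\tau_{ab}$ and $\mathcal A=D_a^*\partial_a=\partial_a^*D_a$.

For $v\in C_c^\infty$ put
$$S=\nabla_x^2v,\qquad N=\tau S,\qquad M=\tau S\tau,\qquad W_a=\partial_c^*M_{ac}=D_c^*N_{ac},\qquad J_{ab}=\partial_bW_a .$$
Since $N_{ac}=D_a\partial_cv$, the second commutation relation gives $W_a=D_a(\mathcal A-1)v$. Thus $\partial_a^*W_a=\mathcal A(\mathcal A-1)v$, and $J\tau$ is symmetric. As $N\tau$ is also symmetric, $J-N$ has real eigenvalues. Therefore
$$\operatorname{tr}J^2\ge2\operatorname{tr}(JN)-\operatorname{tr}N^2 .\tag{3.1}$$

We have $\operatorname{tr}(JN)=(\partial_bW_a)N_{ba}=(D_bW_a)S_{ba}$. Insert the two formulas for $W$, commute, and integrate by parts:
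$$\mathbb E\operatorname{tr}(JN)=\mathbb E\operatorname{tr}(\nabla^2U\,M\tau^{-1}M)+\mathbb E\,(\partial_bM_{ac})(\partial_cN_{ba}),$$
$$\mathbb E\operatorname{tr}(JN)=\mathbb E\operatorname{tr}N^2+\mathbb E\,(D_bN_{ac})(D_cS_{ba}).$$

We claim that the last integrands of these two lines have a nonnegative sum. Both are invariant under dual linear changes of $x$ and $y$. So at a given point we may assume $\tau=I$ and $S=\operatorname{diag}(\sigma_a)$. Write $T=D_aD_bD_c\Phi$ and $R=\partial_a\partial_b\partial_cv$, both symmetric in $a,b,c$. Symmetrizing in $a$ and $c$, the sum is
$$\sum_{a,b,c}\Big[\big(R+T(\sigma_a+\sigma_c)\big)(R+T\sigma_a)+(R+T\sigma_c)R\Big]=2\sum_{a,b,c}\Big(R+T\,\frac{\sigma_a+\sigma_c}2\Big)^2\ge0 .$$
Adding the two identities and using (3.1), we obtain
$$\mathbb E\operatorname{tr}(\nabla^2U\,M\tau^{-1}M)\le\mathbb E\operatorname{tr}J^2 .\tag{3.2}$$

Put $g=\partial_a^*W_a$. Integration by parts gives $\mathbb E\varphi g=\mathbb E\operatorname{tr}(\nabla^2\varphi\,M)$. It also gives $w=\mathbb E\operatorname{tr}(\nabla^2\varphi\,\tau)$, using a cutoff and the boundedness of $\tau$ and $\nabla^2\varphi$. By Cauchy–Schwarz and (3.2),
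$$(\mathbb E\varphi g)^2\le w\,\mathbb E\operatorname{tr}(\nabla^2\varphi\,M\tau^{-1}M)\le w\,\mathbb E\operatorname{tr}J^2 .$$
For a constant vector $u$, the first commutation relation, applied to the field $W-u$, gives
$$\mathbb E(g-u\cdot\nabla U)^2=\mathbb E\operatorname{tr}J^2+\mathbb E\,\nabla^2U[W-u]\ge\mathbb E\operatorname{tr}J^2 .$$
Hence
$$(\mathbb E\varphi g)^2\le w\,\mathbb E(g-u\cdot\nabla U)^2 .$$
By Fact A, this holds for every $g\in L^2(\mu)$ orthogonal to the affine functions.

Taking $g=\varphi_\perp$ and $u=0$ gives the first claim. For the second, take $g=u\cdot(\nabla U-x)$, which is orthogonal to the affine functions by isotropy. Then $\mathbb E\varphi g=\mathbb E\varphi_\perp g=u\cdot\mathbb E\nabla\varphi_\perp$, and the right side equals $w|u|^2$. ∎

## 4. The key estimate

For $\Sigma>0$ put $\|B\|_\Sigma^2=\operatorname{tr}(\Sigma^{-1}B\Sigma B^T)$. Set
$$C_0=4(1+\gamma^2)(1+8\gamma^2).$$

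**Proposition 5.** *Let $U$ be regular, and let $\varphi$ be smooth with $0\le\nabla^2\varphi\le\nabla^2U$. Let $Z$ have density proportional to $e^{-U}$ and covariance $\Sigma$. Then the matrix $P_{ij}=\operatorname{Cov}(Z_i,\partial_j\varphi(Z))$ satisfies*
$$\|P\|_\Sigma^2\le C_0\operatorname{tr}P .$$

*Proof.* The statement is affinely invariant, so assume that $Z$ is isotropic. We run stochastic localization. We show that $\|P\|_\Sigma^2$ cannot decay quickly in expectation, while its time integral is controlled by $\operatorname{tr}P$.

Let $\mu_t$ have density proportional to $\exp(-U(z)+\theta_t\cdot z-\frac12A_t[z])$, with mean $b_t$ and covariance $\Sigma_t$. Here
$$d\theta_t=\Sigma_t^{-1/2}dW_t+\Sigma_t^{-1}b_t\,dt,\qquad dA_t=\Sigma_t^{-1}dt,\qquad\theta_0=0,\quad A_0=0,$$
and $W_t$ is a standard Brownian motion. By (2.1) and Gronwall's lemma, $A_t$ and $\Sigma_t^{\pm1}$ are bounded on bounded time intervals. On such intervals $b_t$ grows at most linearly in $\theta_t$. So the solution exists for all time.

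For $F$ of polynomial growth, Itô's formula gives the standard identity
$$d\,\mathbb E_tF=\operatorname{Cov}_t(F,Z)\cdot\Sigma_t^{-1/2}dW_t .$$
It follows that $\operatorname{Cov}_t(Z,F)$ has drift $-\operatorname{Cov}_t(Z,F)$. Define
$$P_t=\operatorname{Cov}_t(Z,\nabla\varphi),\qquad w_t=\operatorname{tr}P_t,\qquad a_t=\mathbb E_t\nabla\varphi-\Sigma_t^{-1}\operatorname{Cov}_t(Z,\varphi),\qquad Y_t=\Sigma_t[a_t].$$
The matrices $P_t$ are bounded, because $\nabla\varphi$ is Lipschitz and $\mu_t$ is uniformly log-concave. Hence
$$\mathbb EP_t=e^{-t}P_0.$$
Lemma 4, applied to $\mu_t$ in isotropic position, gives $0\le Y_t\le w_t$.

We now compute the drifts of two affinely invariant quantities. Both quantities and their drifts are bounded on bounded time intervals, so we may take expectations. At the time in question we choose coordinates with $b_t=0$ and $\Sigma_t=I$. With $\kappa_i=\mathbb E_t[Z_i\,Z\otimes Z]$,
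$$d\Sigma=\sum_i\kappa_i\,dW^i-I\,dt,\qquad d\Sigma^{-1}=-\sum_i\kappa_i\,dW^i+\Big(I+\sum_i\kappa_i^2\Big)dt .$$
By (2.2) and the symmetry of third moments,
$$\Big\|\sum_iu_i\kappa_i\Big\|\le\gamma|u|,\qquad\sum_i\kappa_i^2\le\gamma^2I .\tag{4.1}$$

*Slow decay.* For a fixed matrix $B$, the drift of $\|B\|_{\Sigma_t}^2$ is
$$\sum_i\big(\|\kappa_iB\|^2-\langle\kappa_iB,B\kappa_i\rangle\big)\le2\gamma^2\|B\|^2 .$$
So $\mathbb E\|B\|_{\Sigma_t}^2\le e^{2\gamma^2t}\|B\|_{\Sigma_0}^2$. Take $B=P_0^T$. Then
$$e^{-t}\|P_0\|^2=\mathbb E\operatorname{tr}(BP_t)\le\mathbb E\big[\|B\|_{\Sigma_t}\|P_t\|_{\Sigma_t}\big].$$
By Cauchy–Schwarz,
$$\mathbb E\|P_t\|_{\Sigma_t}^2\ge e^{-2(1+\gamma^2)t}\|P_0\|^2 .\tag{4.2}$$

*The time integral.* Adding an affine function to $\varphi$ changes neither $a_t$ nor $P_t$. So at the time in question we may assume $\varphi=\varphi_\perp$. Put $G=\mathbb E_t[\varphi\,Z\otimes Z]$. By (2.2) and Lemma 4, $\|G\|\le\gamma\sqrt w$.

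At this time $\operatorname{Cov}_t(Z,\varphi)=0$, $d\operatorname{Cov}_t(Z,\varphi)=G\,dW$ and $d\,\mathbb E_t\nabla\varphi=P^TdW$. Therefore
$$da=(P^T-G)\,dW+\sum_i\kappa_iGe_i\,dt .$$
The drift of $Y=\Sigma[a]$ is
$$\|P^T-G\|^2-|a|^2+2\sum_ia\cdot\kappa_iGe_i+2\sum_ia\cdot\kappa_i(P^T-G)e_i
=\|P^T-G\|^2-|a|^2+2\Big\langle\sum_ia_i\kappa_i,P^T\Big\rangle .$$
By (4.1) and $|a|^2\le w$, this is at least
$$\|P\|^2-4\gamma\sqrt w\,\|P\|-w\ \ge\ \tfrac12\|P\|^2-(1+8\gamma^2)w .$$
Integrate over time, using $Y_0\ge0$ and $\mathbb EY_t\le\mathbb Ew_t=e^{-t}w_0\to0$. This gives
$$\int_0^\infty\mathbb E\|P_t\|_{\Sigma_t}^2\,dt\le2(1+8\gamma^2)w_0 .$$
Comparison with (4.2) proves the proposition. ∎

## 5. A Prékopa–Leindler inequality with an intersection term

From now on
$$c=\frac1{2000\,C_0}.$$
Fix $\beta\in(\frac12,1)$ and put
$$\lambda=1-\beta,\qquad r=c(\beta-\lambda),\qquad h_\beta=-\beta\log\beta-\lambda\log\lambda .$$
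For regular $V$ define
$$\Lambda(V)=\min_{\theta\in\mathbb R^n}\log\int e^{-V(z)+\theta\cdot z}\,dz .$$
The minimum is attained at the unique $\theta$ for which the probability measure $\mu_V\propto e^{-V+\theta\cdot z}$ is centered. Adding a linear function to $V$ changes neither $\Lambda(V)$ nor $\mu_V$.

**Theorem 6.** *Let $F,G,H,\varphi,\psi$ be regular. Suppose that*
$$\Delta(x,y):=\beta F(x)+(\lambda+r)G(y)-H(x+y)-r\varphi(x)-r\psi(y)$$
*is nonnegative and tends to $\infty$ as $|x|+|y|\to\infty$. Then*
$$\Lambda(H)+r\Lambda(\varphi+\psi)\ \ge\ \beta\Lambda(F)+(\lambda+r)\Lambda(G)+nh_\beta .$$

We need an elementary lemma.

**Lemma 7.** *Let $s,q>0$, $u,v\in(0,1]$ and $0\le p\le C_0q$. Suppose that*
$$\frac{\beta t^2}{s^2}+\lambda+r\ \ge\ \frac{(1+t)^2}{u(1+s)^2}+\frac{r\,(1+p(t-1))^2}{v}\qquad\text{for all }t\in\mathbb R,\tag{5.1}$$
$$\frac{\beta}{s^2}+\lambda+r\ \ge\ \frac{4}{u(1+s)^2}+rq .\tag{5.2}$$
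*Then $p=0$ and $u=v=1$.*

*Proof.* If $s>1$, take $t=s$ in (5.1). This gives $1+r\ge1/u+r(1+p(s-1))^2/v$, and the conclusion follows.

Suppose that $s\le1$. We derive a contradiction. Put $\rho=s/(1+s)$ and
$$d=\beta-\rho=\frac{\beta-\lambda}2+\frac{1-s}{2(1+s)}>0 .$$
Then $r\le2cd$ and $1-s\le4d$. The function $E(t)=\beta t^2/s^2+\lambda-(1+t)^2/(1+s)^2$ satisfies
$$E(s(1-\sigma))=-2d\sigma+(\beta-\rho^2)\sigma^2\le-2d\sigma+\sigma^2 .\tag{5.3}$$

Take $t=s(1-d)$, so that $0\le1-t\le5d$. Then (5.1) and (5.3) give
$$r-d^2\ \ge\ r\,(1-p(1-t))^2\ \ge\ \max\{0,\ r-10rpd\}.$$
Thus $d^2\le r$ and $d\le10rp$. The first inequality gives $d\le2c$, so $s\ge\frac12$.

Now apply (5.3) with $\sigma=1-1/s$, for which $|\sigma|\le8d$. It gives $E(1)\le80d^2\le80r$. By (5.2), $q\le81$. Hence
$$d\le10rp\le810\,C_0r\le1620\,C_0c\,d<d,$$
a contradiction. ∎

*Proof of Theorem 6.* Let $\mathcal C$ be the closed convex cone of quadruples $A=(A_1,\dots,A_4)$ of positive semidefinite matrices such that
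$$\beta A_1[\xi]+(\lambda+r)A_2[\zeta]\ \ge\ A_3[\xi+\zeta]+rA_4[\zeta]\qquad\text{for all }\xi,\zeta.\tag{5.4}$$
For $x,y\in\mathbb R^n$ and $A\in\mathcal C$, define functions of $z$ by
$$V_1=F(x+z)+\tfrac12A_1[z],\qquad V_2=G(y+z)+\tfrac12A_2[z],$$
$$V_3=H(x+y+z)+\tfrac12A_3[z],\qquad V_4=\varphi(x+z)+\psi(y+z)+\tfrac12A_4[z].$$
Put
$$\mathcal F(x,y,A)=\Lambda(V_3)+r\Lambda(V_4)-\beta\Lambda(V_1)-(\lambda+r)\Lambda(V_2)-nh_\beta .$$
We must show that $\mathcal F(0,0,0)\ge0$.

Fix $\varepsilon\in(0,1)$, independent of $x,y,A$, such that $A_i+\varepsilon I\le\nabla^2V_i\le A_i+\varepsilon^{-1}I$ for each $i$. By (2.1), the covariance $\Sigma_i$ of $\mu_{V_i}$ satisfies
$$\varepsilon I\le\Sigma_i^{-1}\le\varepsilon^{-1}(I+A_i).\tag{5.5}$$

**Step 1: a lower bound.** Every positive definite quadruple $A\in\mathcal C$ satisfies
$$\beta\log\det A_1+(\lambda+r)\log\det A_2\ \ge\ \log\det A_3+r\log\det A_4+2nh_\beta .\tag{5.6}$$
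Both sides have total weight $1+r$, so to prove this we may choose a basis in which $A_2=I$ and $A_1=\operatorname{diag}(s_j^{-2})$. Taking $(\xi,\zeta)=(s_je_j,e_j)$ in (5.4) and using $\log t\le t-1$ gives
$$\log\big((1+s_j)^2(A_3)_{jj}\big)+r\log(A_4)_{jj}\le0 .$$
Now (5.6) follows from Hadamard's inequality and $1+s\ge s^\beta e^{h_\beta}$.

Comparing $V_i$ with quadratic functions gives
$$-\tfrac12\log\det(A_i+\varepsilon^{-1}I)\ \le\ \Lambda(V_i)+V_i(0)-\tfrac n2\log2\pi\ \le\ -\tfrac12\log\det(A_i+\varepsilon I).$$
The quadruple $\varepsilon(I,I,\beta\lambda I,\beta\lambda I)$ lies in $\mathcal C$. Add it to $A$ and apply (5.6). We obtain
$$\mathcal F(x,y,A)\ge\Delta(x,y)-\omega(A_3)-r\omega(A_4),\qquad\omega(B)=\frac12\log\frac{\det(B+\varepsilon^{-1}I)}{\det(B+\beta\lambda\varepsilon I)} .\tag{5.7}$$
The function $\omega$ is bounded on positive semidefinite matrices, and $\omega(B)\to0$ when $(I+B)^{-1}\to0$.

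**Step 2: a penalized minimum.** For $\delta,\eta>0$ consider
$$\mathcal F(x,y,A)+\delta\sum_{i=3,4}\operatorname{tr}(I+A_i)^{-1}+\eta\sum_{i=1,2}\log\det(I+A_i).$$
By (5.4), $A_3+rA_4\le(\lambda+r)A_2$. Together with (5.7), this shows that the continuous function above is coercive on $\mathbb R^{2n}\times\mathcal C$. Let $(x,y,A)$ be a minimizer.

We shall show that, for fixed $\delta$ and along a sequence $\eta\to0$,
$$(I+A_3)^{-1}\to0\qquad\text{and}\qquad(I+A_4)^{-1}\to0 .\tag{5.8}$$
Given this, comparison with the point $(0,0,0)$ and (5.7) yield $\mathcal F(0,0,0)+2n\delta\ge0$. Letting $\delta\to0$ then proves the theorem.

**Step 3: the second-order condition in $(x,y)$.** Let $V$ vary in a one-parameter subfamily of one of the four families above, and let $Z\sim\mu_V$ have covariance $\Sigma$. Differentiation under the integral sign and the implicit function theorem give
$$\dot\Lambda=-\mathbb E\dot V,\qquad\ddot\Lambda=\big(\operatorname{Var}\dot V-\mathbb E\ddot V\big)-\Sigma^{-1}\big[\operatorname{Cov}(Z,\dot V)\big].\tag{5.9}$$
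The term in parentheses is the second derivative of the logarithm of the integral at fixed $\theta$.

Move $(x,y)$ in the direction $(\xi,\zeta)$. Up to a linear function of $z$,
$$V_1=(F+\tfrac12A_1[\cdot])(x+z)-\tfrac12A_1[x].$$
For the translated function, the term in parentheses in (5.9) vanishes and $\operatorname{Cov}(Z,\dot V)=\xi$. So the second derivative of $\Lambda(V_1)$ is $(A_1-\Sigma_1^{-1})[\xi]$. In the same way, those of $\Lambda(V_2)$ and $\Lambda(V_3)$ are $(A_2-\Sigma_2^{-1})[\zeta]$ and $(A_3-\Sigma_3^{-1})[\xi+\zeta]$.

Up to a linear function of $z$,
$$V_4=\varphi(x+z)+(\psi+\tfrac12A_4[\cdot])(y+z)-\tfrac12A_4[y].$$
The first two summands are jointly convex in $(x,y,z)$. For their sum, the term in parentheses in (5.9) is nonpositive by Prékopa's theorem. Put
$$P=\operatorname{Cov}\big(Z,\nabla\varphi(x+Z)\big),\qquad Z\sim\mu_{V_4}.$$
Since $\operatorname{Cov}(Z,\nabla V_4)=I$, we have $\operatorname{Cov}(Z,\dot V)=P\xi+(I-P)\zeta$. So the second derivative of $\Lambda(V_4)$ is at most $A_4[\zeta]-\Sigma_4^{-1}[\zeta+P(\xi-\zeta)]$.

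The second derivative of $\mathcal F$ is nonnegative at the minimizer. Using (5.4) to discard the matrices $A_i$, we get, for all $\xi,\zeta$,
$$\beta\Sigma_1^{-1}[\xi]+(\lambda+r)\Sigma_2^{-1}[\zeta]\ \ge\ \Sigma_3^{-1}[\xi+\zeta]+r\Sigma_4^{-1}[\zeta+P(\xi-\zeta)].\tag{5.10}$$

Choose dual bases $(e_j)$ and $(\ell_j)$ of $\mathbb R^n$, and numbers $s_j>0$, such that
$$\Sigma_2=\sum_je_j\otimes e_j,\qquad\Sigma_1=\sum_js_j^2\,e_j\otimes e_j.$$
Define
$$u_j=\frac{\Sigma_3[\ell_j]}{(1+s_j)^2},\qquad v_j=\Sigma_4[\ell_j],\qquad q_j=\Sigma_4^{-1}[e_j],\qquad p_j=\ell_j\cdot Pe_j .$$
Take $(\xi,\zeta)=(te_j,e_j)$ in (5.10) and use $\Sigma^{-1}[z]\ge(\ell_j\cdot z)^2/\Sigma[\ell_j]$. This shows that $(s_j,u_j,v_j,p_j)$ satisfies (5.1). Taking $t=1$ and leaving the last term unchanged gives (5.2).

**Step 4: the first-order condition in $A$.** For $B\in\mathcal C$, the derivative of the penalized function in the direction $B$ is nonnegative. Put $\eta'=2\eta/(\varepsilon\lambda)$. By (5.9) and (5.5),
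$$\operatorname{tr}(B_3\Sigma_3+rB_4\Sigma_4)+2\delta\sum_{i=3,4}\operatorname{tr}\big((I+A_i)^{-2}B_i\big)\ \le\ (1+\eta')\operatorname{tr}\big(\beta B_1\Sigma_1+(\lambda+r)B_2\Sigma_2\big).$$

First take $B=(0,\frac r{\lambda+r}Q,0,Q)$ with $Q\ge0$ arbitrary. This gives
$$\Sigma_4+\frac{2\delta}r(I+A_4)^{-2}\le(1+\eta')\Sigma_2,\quad\text{hence}\quad v_j+\frac{2\delta}r|(I+A_4)^{-1}\ell_j|^2\le1+\eta' .\tag{5.11}$$
Next take
$$B=\Big(\frac{1+s_j}{\beta s_j},\ \frac{1+s_j}{\lambda+r},\ 1,\ 0\Big)\,\ell_j\otimes\ell_j .$$
It lies in $\mathcal C$ because $(a+b)^2\le(1+s)(a^2/s+b^2)$. This gives
$$u_j+\frac{2\delta}{(1+s_j)^2}|(I+A_3)^{-1}\ell_j|^2\le1+\eta' .\tag{5.12}$$

**Step 5: conclusion.** By Cauchy–Schwarz, $p_j^2\le q_j\,(P\Sigma_4P^T)[\ell_j]$. By (5.11),
$$\sum_j\ell_j\otimes\ell_j=\Sigma_2^{-1}\le(1+\eta')\Sigma_4^{-1}.$$
Proposition 5, applied to $\mu_{V_4}$ and $\varphi(x+\cdot)$, therefore gives
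$$\sum_j\frac{p_j^2}{q_j}\le(1+\eta')\|P\|_{\Sigma_4}^2\le(1+\eta')\,C_0\sum_jp_j .\tag{5.13}$$

Let $\eta\to0$. We have $u_j,v_j\le1+\eta'$, and all the parameters stay in compact sets:

- Since $\lambda+r<1$, taking $t=0$ in (5.1) bounds $s_j$ away from $0$. It also bounds $|p_j|$.
- Since $\beta<1$, letting $t\to\infty$ in (5.1) bounds $s_j$ from above.
- Taking $t=s_j$ gives $u_j\ge1/(1+r)$.
- Inequality (5.2) bounds $q_j$ from above. Then $q_jv_j\ge1$ bounds both $q_j$ and $v_j$ away from $0$.

Pass to a subsequence along which all these numbers converge. The limits satisfy (5.1), (5.2) and $u_j,v_j\le1$. By (5.13), they also satisfy
$$\sum_j\frac{p_j(p_j-C_0q_j)}{q_j}\le0 .$$
A negative term would have $0<p_j<C_0q_j$, which Lemma 7 forbids. So every term vanishes. Then $0\le p_j\le C_0q_j$ for every $j$, and Lemma 7 gives $u_j=v_j=1$.

By (5.11) and (5.12), it follows that $\sum_j|(I+A_i)^{-1}\ell_j|^2\to0$ for $i=3,4$. Since $\sum_j\ell_j\otimes\ell_j=\Sigma_2^{-1}\ge\varepsilon I$, this proves (5.8). ∎

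## 6. Proofs of Theorem 1 and the corollaries

Following [LSX], for a convex set $K\subset\mathbb R^n$ with $0$ in its interior put
$$\Psi(K)=\inf_\theta\int_Ke^{\theta\cdot z}\,dz .$$
This functional is positive, monotone and homogeneous of degree $n$, and $\Psi(K)\le|K|$. By Jensen's inequality, the infimum is attained at any $\theta$ for which $e^{\theta\cdot z}\mathbf 1_K$ is integrable with barycenter $0$. In particular, $\Psi(K)=|K|$ for a convex body with centroid $0$.

**Theorem 8.** *Let $K,L\subset\mathbb R^n$ be convex sets with $0$ in their interiors and $\Psi(L)\le\Psi(K)<\infty$. Put $\bar k=\Psi(K)^{1/n}$, $\bar l=\Psi(L)^{1/n}$ and $\bar m=\Psi(K\cap L)^{1/n}$. Then*
$$\Psi(K+L)^{1/n}\ \ge\ \bar k\,(\bar l/\bar m)^c+\bar l\,(\bar m/\bar l)^c\ \ge\ 2\sqrt{\bar k\bar l}\,\cosh\big(c\log(\bar k/\bar m)\big).$$

*Proof.* We first show that, for every $\beta\in(\frac12,1)$,
$$\Psi(K+L)\,\Psi(K\cap L)^r\ \ge\ e^{nh_\beta}\,\Psi(K)^\beta\,\Psi(L)^{\lambda+r}.\tag{6.1}$$

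Suppose that $K$ and $L$ are bounded. For a bounded convex set $E$, the function $d_E=\operatorname{dist}(\cdot,E)^2$ is convex and has a $2$-Lipschitz gradient. Let $\chi_j$ be an even mollifier supported in the ball of radius $1/j$, and put
$$V_E=j\,(d_E*\chi_j)+|z|^2/j .$$
Then $V_E$ is regular and $0\le V_E-jd_E-|z|^2/j\le1/j$. Consequently
$$V_{K+L}(x+y)\le2V_K(x)+2V_L(y)+1/j .$$
So Theorem 6 applies to
$$\varphi=V_K,\qquad\psi=V_L,\qquad H=V_{K+L}-\frac1j,\qquad F=\frac4\beta V_K,\qquad G=\frac4{\lambda+r}V_L .$$

Let $j\to\infty$. Dominated convergence at each fixed $\theta$ gives
$$\limsup\Lambda(H)\le\log\Psi(K+L),\qquad\limsup\Lambda(\varphi+\psi)\le\log\Psi(K\cap L).$$
Also $\Lambda(F)\ge\log\Psi(K)-\sup_KF$ with $\sup_KF\to0$, and likewise for $G$. This proves (6.1) for bounded sets.

In general, intersect $K$ and $L$ with the ball of radius $R$ about $0$, obtaining $K_R$ and $L_R$. By monotonicity, it suffices to show that $\Psi(K_R)\to\Psi(K)$, and likewise for $L$. The minimizers $\theta_R$ for $K_R$ are bounded, because $K_R$ contains a fixed ball about $0$ and $\Psi(K_R)\le\Psi(K)$. Fatou's lemma along a convergent subsequence gives the required limit.

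Now put $g=(\bar l/\bar m)^c\ge1$. Since $r=c(\beta-\lambda)$, inequality (6.1) reads
$$\Psi(K+L)^{1/n}\ge\Big(\frac{\bar kg}\beta\Big)^\beta\Big(\frac{\bar l}{g\lambda}\Big)^\lambda .$$
By continuity this also holds for $\beta=\frac12$. Choosing $\beta=\bar kg/(\bar kg+\bar l/g)\in[\frac12,1)$ gives the first inequality of the theorem.

The middle expression in the theorem equals
$$2\sqrt{\bar k\bar l}\,\cosh\big(\tfrac12\log(\bar k/\bar l)+c\log(\bar l/\bar m)\big).$$
Since $c\le\frac12$, the second inequality follows. ∎

*Proof of Theorem 1.* Move both centroids to $0$. Then $\bar k=k$, $\bar l=l$, $\Psi(K+L)\le|K+L|$ and
$$\bar m\le|K\cap L|^{1/n}\le m\le l .$$
Since $kg+l/g$ is increasing for $g\ge1$, Theorem 8 gives both forms of (1.2).

For (1.3), put $q=l/m$, so that $(k-m)(l-m)/m=(q-1)(k-l/q)$. By (1.2),
$$|K+L|^{1/n}-k-l\ge(q^c-1)(k-lq^{-c}).$$
We have $q^c-1\ge c(q-1)/q$ and $k-lq^{-c}\ge c(k-l/q)$. This proves (1.3) when $q\le16$.

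If $q>16$, use
$$|K||L|=\int|K\cap(L+x)|\,dx\le m^n|K-L|\le(4m)^n|K+L|.$$
The last step is the Rogers–Shephard inequality for $K+L$, whose difference body contains a translate of $K-L$. Thus $|K+L|^{1/n}\ge kq/4\ge k+l+kq/8$, which implies (1.3). ∎

*Proof of Corollary 2.* By Brunn–Minkowski, $v(t)=|(1-t)K+tL|^{1/n}$ is concave, and $v(0)=1$. Put $b=\frac1n\log|K\cap L|$. Theorem 1 gives
$$v(\tfrac12)\ge\cosh(cb)\ge1+c^2b^2/2 .$$
Hence $v(t)\ge1+c^2b^2t$ for $t\le\frac12$. Also $|K\triangle L|=2(1-|K\cap L|)\le2n|b|$. The perimeter bound follows from $v'(0)=\frac1n\int_{\partial K}h_L(\nu_K)-1$. ∎

*Proof of Corollary 3.* Assume that both barycenters are $0$. In $\mathbb R^{n+1}$ consider the convex sets
$$K=\{(x,s):e^{-s}\le af(x)\},\qquad L=\{(x,s):e^{-s}\le bg(x)\}.$$
Changing $a$ or $b$ translates the corresponding set in the $s$ direction. So we can choose $a,b>0$ such that $e^{-s}\mathbf 1_K$ and $e^{-s}\mathbf 1_L$ have barycenter $0$. Then $\Psi(K)=a$ and $\Psi(L)=b$.

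Using the weight $e^{-s}$ in the definition of $\Psi$ gives
$$\Psi\Big(\frac{K+L}2\Big)\le\sqrt{ab}\int h,\qquad\Psi(K\cap L)\le\max(a,b)\int\min(f,g).$$
Theorem 8 in dimension $n+1$ now yields
$$\int h\ \ge\ \cosh^{n+1}\Big(\frac c{n+1}\log\int\min(f,g)\Big).$$
Conclude using $\cosh t\ge1+t^2/2$ and $\|f-g\|_1=2\big(1-\int\min(f,g)\big)$. ∎

## 7. The sharp constant for unconditional bodies

**Proposition 9.** *Dar's inequality (1.1) holds when $K$ and $L$ are unconditional with respect to the same basis.*

*Proof.* By symmetry and Brunn–Minkowski, $m^n=|K\cap L|$. Let $K_+,L_+,C_+$ be the interiors of the parts of $K$, $L$ and $K\cap L$ in the positive orthant.

Let $S:C_+\to K_+$ and $T:C_+\to L_+$ be the Knothe maps between the uniform measures. The components $S_i,T_i$ depend only on $x_1,\dots,x_i$ and tend to $0$ as $x_i\to0$. Their derivatives $s_i=\partial_iS_i$ and $t_i=\partial_iT_i$ are positive and continuous in $x_i$. Moreover,
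$$\prod_is_i=(k/m)^n,\qquad\prod_it_i=(l/m)^n.$$

Define
$$\Theta_i(x)=\int_0^{x_i}\min(s_i,t_i)(x_1,\dots,x_{i-1},y)\,dy.$$
Since $0<\Theta_i\le\min(S_i,T_i)$, unconditionality shows that $\Theta$ maps $C_+$ into $C_+$.

The maps $\Theta$ and $S+T$ are triangular, and their $i$th components increase strictly in $x_i$. By Fubini's theorem, the volume of the image of each is the integral of the product of its diagonal derivatives.

Put $\alpha=\big(\prod_i\min(s_i,t_i)\big)^{1/n}$ and $R=kl/m^2\ge1$, and let $\mathbb E$ denote the average over $C_+$. The map $\Theta$ gives $\mathbb E\alpha^n\le1$, so $\mathbb E\alpha\le1$. Superadditivity of the geometric mean, applied to $s_i+t_i=\min(s_i,t_i)+\max(s_i,t_i)$, gives
$$\prod_i(s_i+t_i)^{1/n}\ge\alpha+R/\alpha.$$
Therefore
$$\frac{|K+L|^{1/n}}m\ \ge\ \mathbb E\Big(\alpha+\frac R\alpha\Big)\ \ge\ \mathbb E\alpha+\frac R{\mathbb E\alpha}\ \ge\ 1+R .\qquad∎$$
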